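\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{theo}{Theorem}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\Q{\mathbb{Q}}
\def\Qp{\mathbb{Q}_p}
\def\Zp{\mathbb{Z}_p}
\def\bQp{\overline{\mathbb{Q}}_p}
\def\bZp{\overline{\mathbb{Z}}_p}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\O{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\m{\mathfrak{m}}
\def\q{\mathfrak{q}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\fL{\mathfrak{L}}
\def\fV{\mathfrak{V}}
\def\bk{\bar{k}}
\def\bw{\bar{\varpi}}
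\def\lb{\llbracket}
\def\rb{\rrbracket}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ad}{ad}

\title{On the noetherianity of $p$-adic Hecke algebras of definite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group over $\Q$ with $G(\mathbb R)$ compact. Emerton conjectured that the $p$-adic Hecke algebra of $G$ is noetherian of Krull dimension $1+\dim B$. For $p$ outside a small set depending only on the Dynkin type, we deduce this from the existence of Galois representations in a single representation of the dual group with finite kernel. These Galois representations need not determine the Hecke operators. Combined with Shin's weak transfer, this gives the conjecture for central quotients of definite classical groups, and in particular for definite forms of $\mathrm{SO}_{2n}$, $\mathrm{PGSO}_{2n}$ and $\mathrm{PGSp}_{2n}$ at every odd prime.
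\end{abstract}

\maketitle

\section*{Introduction}
Let $G$ be a connected reductive group over $\Q$ such that $G(\mathbb R)$ is compact, and let $B$ be a Borel subgroup of $G_{\overline{\Q}}$. Fix a prime $p$ and a tame level. The completed homology $M$ of $G$ is a finite free module over the Iwasawa algebra $\Lambda$ of any small compact open subgroup of $G(\Qp)$. The spherical Hecke operators topologically generate a commutative subalgebra $\T \subset \End_\Lambda(M)$. Emerton \cite[\S 3.1]{Eme14} conjectured that every local factor of $\T$ is noetherian of Krull dimension $1 + \dim B$.

Since $\T$ comes with infinitely many generators, already the first assertion is not formal; see \cite[\S 5]{EP20}. The usual way to prove it is to exhibit $\T$ as a quotient of a Galois pseudodeformation ring, and this needs Galois representations from which \emph{every} Hecke operator can be recovered. The standard representation is enough for unitary, symplectic and odd orthogonal groups. It is not enough for $\mathrm{SO}_{2n}$, where it loses the sign of the Pfaffian at each prime. Nor is it enough for $\mathrm{PGSp}_{2n}$, where one needs spin representations, which are constructed in \cite{KS23} under a Steinberg hypothesis. In such cases $\T$ arises from a noetherian ring by adjoining infinitely many integral elements, and these could a priori be independent.

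The formula for the dimension is known for modular curves; see \cite{Zha25} for $p>3$ and \cite{OAI26} for $p=2$. In the presence of Taylor--Wiles patching, Gee and Newton \cite{GN22} derive it from a bound on the Gelfand--Kirillov dimension of mod $p$ Hecke eigenspaces. That bound is proved in \cite{BHHMS23, DLH26} for $\GL_2$ and its inner forms under genericity assumptions.

The aim of this paper is to show that an incomplete supply of Galois representations suffices for the whole conjecture. The two hypotheses below are made precise in \S\ref{sec:conj}.

\begin{theo}
Suppose that $p$ is admissible for $G$, and that the algebraic modular forms on $G$ have Galois representations in one representation of the dual group with finite kernel. Then for every tame level and every maximal ideal $\m$ of $\T$:
\begin{enumerate}
\item $\T_\m$ is noetherian and equidimensional of dimension $1+\dim B$;
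\item $M/\m M$ has Gelfand--Kirillov dimension $\dim G/B$;
\item every closed point of $\Spec \T_\m[1/p]$ has a nonzero eigenspace in completed cohomology.
\end{enumerate}
\end{theo}

We make no assumption on the residual representation, and $G$ may be ramified or non-quasi-split at $p$. Every odd prime is admissible for symplectic and orthogonal groups. For central quotients of classical groups, the Galois representations are provided by Shin \cite{Shi24}. His theorem assumes the weighted fundamental lemma in its twisted form, so our Corollary \ref{cor:classical} does too. We construct no new Galois representations. In particular we do not prove the conjecture for spin groups or exceptional groups, but only reduce it to a weak form of reciprocity.

The proof has two independent parts. The first is a finiteness theorem, valid for all $G$ and $p$: if $M/\m M$ has dimension at most $\dim G/B$, then (1)--(3) hold. Counting classical eigenforms bounds the Hilbert function of $\T$. The hypothesis on $M/\m M$ lets us embed a graded ring of $\T$ in a free module over a polynomial ring in $1+\dim B$ variables. Together these force finite generation. The argument resembles the classical proof that the centralizer of an ordinary differential operator is finitely generated \cite{Ami58}. To obtain (3) we produce a faithful finitely generated $\T$-module out of $M$ and apply Nakayama's lemma, as Tung \cite{Tun21} does with Colmez's functor for $\GL_2(\Qp)$.

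The second part bounds the dimension of $M/\m M$. Following Dospinescu, Pa\v sk\=unas and Schraen \cite{DPS25}, we use the density of algebraic vectors to express the action of the Casimir operators through the Sen polynomial. We then take principal symbols at a radius close to $1$, with Iwahori weights. This idea is due to Sorgdrager \cite{Sor26}, who used it for Banach representations of $\GL_2$ and its inner forms with a fixed infinitesimal character. In a family, the symbols are useful only if the Sen polynomial grows moderately, and we show that it does. The resulting equations define a variety of nilpotent Higgs fields on $\mathbb P^1$. We bound its dimension by an isotropy argument modelled on those of Laumon and Ginzburg for the global nilpotent cone \cite{Lau88, Gin01}.

In \S\ref{sec:conj} we state the conjecture and our results. In \S\ref{sec:iwasawa} we set up filtrations on Iwasawa algebras and prove the finiteness theorem. In \S\ref{sec:gk} we prove the dimension bound and the estimate for Sen weights. These are combined in \S\ref{sec:main}.

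\section*{Notation}
\begin{itemize}
\item $E/\Qp$ is a large finite extension splitting $G$, with ring of integers $\O$, uniformizer $\varpi$ and residue field $k$. We enlarge it freely. The valuation $v_p$ satisfies $v_p(p)=1$.
\item $G_F$ is the absolute Galois group of a field $F$.
\item $d = \dim G$, $\beta = \dim B$ and $\nu = \dim G/B$, so that $d = \beta + \nu$.
\item $\g = \Lie G(\Qp)$, and $Z(\g)$ is the centre of the enveloping algebra of $\g \otimes E$.
\item $V_\lambda$ is the irreducible representation of $G_E$ of highest weight $\lambda$, and $\chi_\lambda : Z(\g) \to E$ is its infinitesimal character.
\item For a uniform open subgroup $K \subset G(\Qp)$, we put $\Lambda = \O\lb K\rb$ and write $\m_\Lambda$ for its maximal ideal. The algebra $D(K)$ of $E$-valued locally analytic distributions is a domain containing $\Lambda$, and $Z(\g)$ lies in its centre \cite{ST03}.
\item For a finitely generated $\Lambda$-module $N$, $\dim N$ is the degree of growth in $n$ of the length of $N/\m_\Lambda^n N$. It does not change when $K$ is shrunk. If $\varpi N = 0$, it is the Gelfand--Kirillov dimension.
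\item We use the standard properties of good filtrations over complete filtered rings \cite{LvO96}. In particular, if the graded ring is commutative and noetherian, the support of $\gr N$ is independent of the good filtration.
\end{itemize}

\section{Emerton's conjecture}\label{sec:conj}
Fix a compact open subgroup $K^p \subset G(\A_f^p)$, and a finite set of primes $\Sigma \ni p$ outside which $K^p$ is a product of hyperspecial subgroups. Completed cohomology is the space of continuous functions on the profinite set $G(\Q)\backslash G(\A_f)/K^p$. Completed homology $M$ is the module of $\O$-valued measures on this set. A sufficiently small $K$ acts on the set freely with finitely many orbits, so $M$ is finite free over $\Lambda$.

Let $\T \subset \End_\Lambda(M)$ be the closure of the $\O$-algebra generated by the spherical Hecke operators outside $\Sigma$. The kernel of $\T \to \End(M/\m_\Lambda M)$ is topologically nilpotent. Hence $\T$ is a finite product of profinite local rings $\T_\m$, and each $M_\m$ is finite free over $\Lambda$. The space
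\[
\cA_\lambda = \Hom_\Lambda(M, V_\lambda)
\]
consists of algebraic modular forms of level $K^pK$, and $\T$ acts on it semisimply \cite{Gro99}. A homomorphism $x : \T \to \bZp$ which occurs in $\cA_\lambda$, for some $K$, is called a \emph{classical point of weight $\lambda$}.

\begin{conj}[Emerton]\label{conj:emerton}
Every $\T_\m$ is noetherian of Krull dimension $1+\beta$.
\end{conj}

Our first result holds for every $G$ and every $p$.

\begin{thm}\label{thm:criterion}
Suppose that $\dim M/\m M \le \nu$. Then:
\begin{enumerate}
\item $\T_\m$ is finite and torsion free over a power series ring $\O\lb y_1, \dots, y_\beta\rb$. In particular it is noetherian and equidimensional of dimension $1+\beta$.
\item $\dim M/\m M = \nu$.
\item Every closed point of $\Spec \T_\m[1/p]$ has a nonzero eigenspace in completed cohomology.
\end{enumerate}
\end{thm}

\begin{definition}\label{def:admissible}
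The prime $p$ is \emph{admissible} for $G$ if it is odd and very good for $G$, and if $p \neq 3$ when $G$ has a simple factor of triality type. Recall that an odd prime is very good if $p \nmid n+1$ for each factor of type $A_n$, $p>3$ when there is an exceptional factor, and $p>5$ when there is a factor of type $E_8$.
\end{definition}

\begin{definition}\label{def:rec}
We say that \emph{weak reciprocity} holds for $G$ at $p$ if there are monic polynomials $P \in Z(\g)[X]$ and $H_\ell \in \T[X]$, for $\ell \notin \Sigma$, all of the same degree $n$, and a nonzero $z_0 \in Z(\g)$, with the following properties.
\begin{enumerate}[label=\textbf{R\arabic*}]
\item\label{R1} $Z(\g)$ is finite over the $E$-subalgebra generated by the coefficients of $P$.
\item\label{R2} For each classical point $x$ of weight $\lambda$ with $\chi_\lambda(z_0) \neq 0$, there is a continuous representation $\rho_x : G_\Q \to \GL_n(\bQp)$ whose Sen polynomial at $p$ is $\chi_\lambda(P)$. For all but finitely many $\ell$, it is unramified at $\ell$ and Frobenius has characteristic polynomial $x(H_\ell)$.
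\end{enumerate}
\end{definition}

\begin{rmk}\label{rmk:BG}
Let $r$ be a representation of the $C$-group of $G$ whose restriction to the dual group has finite kernel. Composing $r$ with the Galois representations conjectured in \cite{BG14} gives \ref{R2}. Under the Harish-Chandra isomorphism, the roots of $P$ are then the weights of $r$, up to sign and additive constants. These weights span the rational character space, so \ref{R1} holds. Weak reciprocity asks only for the composites.
\end{rmk}

\begin{thm}\label{thm:main}
Suppose that $p$ is admissible and that weak reciprocity holds for $G$ at $p$. Then the conclusions of Theorem \ref{thm:criterion} hold for every $\m$. In particular, Conjecture \ref{conj:emerton} holds.
\end{thm}

\section{Preliminaries on Iwasawa algebras}\label{sec:iwasawa}
Take any basis $X_1, \dots, X_d$ of $\g$ and multiply it by a large power of $p$. The elements $g_i = \exp X_i$ then generate a uniform group $K$, whose elements are uniquely of the form $g_1^{x_1}\cdots g_d^{x_d}$ with $x_i \in \Zp$. We may and do assume the following.
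\begin{enumerate}[label=\textbf{K\arabic*}]
\item\label{K1} $[K,K] \subset K^{p^c}$, where $c$ is so large that $\max(c - v_p(n),0) + n/(p-1) > 4$ for all $n \ge 1$.
\item\label{K2} There are regular functions $\phi_1, \dots, \phi_d \in \Qp[G]$ which define an analytic isomorphism $K \cong \Zp^d$ and satisfy $x_i = \sum_{j \ge 1} p^{j-1} P_{ij}(\phi)$. Here $P_{ij}$ is homogeneous of degree $j$ with coefficients in $\Zp$.
\end{enumerate}
For \ref{K2}, choose regular functions that agree with the $x_i$ to first order at the identity, apply the inverse function theorem, and rescale.

Polynomials in $\phi$ are dense in the locally analytic functions on $K$. Hence
\begin{equation}\label{eq:density}
D(K) \longrightarrow \prod_\lambda \End(V_\lambda) \quad \text{is injective.}
\end{equation}

\subsection{Filtrations}
Put $b_i = g_i - 1$ and $\cL = \Lambda\lb t_1, \dots, t_s\rb$, with central variables $t_j$. Every element of $\cL$ is uniquely a sum $\sum c_{\alpha\gamma} b^\alpha t^\gamma$ of ordered monomials with $c_{\alpha\gamma} \in \O$. Given rational numbers $w_i \in [1/(p-1), 2]$, $\tau > 0$ and $N \ge 1$, we set
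\[
\wt\Big(\sum c_{\alpha\gamma} b^\alpha t^\gamma\Big) = \min_{\alpha,\gamma} \big( N v_p(c_{\alpha\gamma}) + \alpha\cdot w + \tau|\gamma| \big).
\]
We write $\bw$ for the symbol of $\varpi$, and keep the letters $b_i, t_j$ for their own symbols.

\begin{lemma}\label{lemma:gr}
The function $\wt$ defines a complete ring filtration on $\cL$, and $\gr\cL$ is the commutative polynomial ring $k[\bw, b, t]$.
\end{lemma}

\begin{proof}
Let $\Fil^n$ be the closed span of all words, ordered or not, in $\varpi, b_i, t_j$ of total weight at least $n$. This is a ring filtration. We have $b_jb_i - b_ib_j = g_ig_j(h-1)$ with $h \in K^{p^c}$. By \ref{K1} and the binomial expansion, $h-1$ has weight greater than $4 \ge w_i + w_j$. So the graded ring is commutative, and $\Fil^n$ is topologically spanned by ordered words. The uniqueness of ordered expansions now gives both assertions.
\end{proof}

The next lemma is a version with parameters of a torsion-freeness statement in \cite{ST03, Sor26}.

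\begin{lemma}\label{lemma:stable}
Let $M = \cL^r/J$ be $\varpi$-torsion free and put $M_0 = M/(\varpi, t)M$. Give both modules the quotient filtration, and fix the $w_i$. There is a $k[b,t]$-module $M'$ with $M'/(t)M' = \gr M_0$ such that
\[
\gr M = M' \otimes_k k[\bw]
\]
whenever $\tau$ and $N/\tau$ are large enough.
\end{lemma}

\begin{proof}
For nonzero $f \in (\cL/\varpi)^r$, first keep the terms of least degree in $t$, and among them those of least weight in $b$. Call the result $\ini(f) \in k[b,t]^r$. As $f$ runs through the image of $J$, these elements span a bigraded submodule $I$. Put $M' = k[b,t]^r/I$. The part of $I$ of degree zero in $t$ is the graded module of the image of $J$ in $k\lb K\rb^r$, so $M'/(t)M' = \gr M_0$.

Choose $f_1, \dots, f_l \in J$ such that the elements $\ini(f_i \bmod \varpi)$ generate $I$. If $\tau$ and $N/\tau$ are large, then $\ini(f_i \bmod \varpi)$ is the symbol of $f_i$ for every $i$. Choose a set of monomials spanning a complement to $I$, and let $C \subset \cL^r$ be their closed $\O$-span.

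We have $J \cap C = 0$. Indeed, both modules are $\varpi$-saturated, so a nonzero intersection would contain some $f$ not divisible by $\varpi$. Then $\ini(f \bmod \varpi)$ would lie both in $I$ and in its complement.

By successive approximation, every $f \in \cL^r$ can be written as $\sum a_if_i + f'$ with $f' \in C$, where all the terms have weight at least $\wt(f)$. If $f \in J$, then $f' = 0$, so the symbol of $f$ lies in $I[\bw]$. Thus $\gr J = I[\bw]$.
\end{proof}

\subsection{A finiteness theorem}
In this subsection $M$ is any nonzero finite free $\Lambda$-module. We let $T \subset \End_\Lambda(M)$ be a closed commutative local $\O$-subalgebra which acts semisimply on every $\cA_\lambda = \Hom_\Lambda(M,V_\lambda)$. By \eqref{eq:density}, $T$ is reduced.

\begin{lemma}\label{lemma:growth}
The image of $T$ in $\End(M/\m_\Lambda^nM)$ has length $O(n^{\beta+1})$ over $\O$.
\end{lemma}

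\begin{proof}
Suppose that $\mu \in \Lambda$ kills all polynomials in $\phi$ of degree at most $3n$. Let $|\alpha| < n$. By \ref{K2}, the function $\alpha!\binom{x}{\alpha}$ is congruent modulo $p^{2n}$ to such a polynomial. Since $v_p(\alpha!) < n$, the coefficient $\mu\big(\binom{x}{\alpha}\big)$ of $b^\alpha$ in $\mu$ is divisible by $p^n$. Hence $\mu \in \m_\Lambda^n$.

These polynomials are sums of matrix coefficients of representations $V_\lambda$ with $\|\lambda\| \le Cn$, for a constant $C$. So the action of $T$ on $M/\m_\Lambda^nM$ factors through its image $T_n$ in $\prod_{\|\lambda\| \le Cn}\End(\cA_\lambda)$. Since $T$ is commutative and acts semisimply, Weyl's dimension formula gives
\[
\operatorname{rank}_\O T_n \le \sum_{\|\lambda\| \le Cn} \dim \cA_\lambda = O(n^{\nu + \operatorname{rank} G}) = O(n^\beta).
\]
The image in question is a quotient of $T_n/\varpi^n$.
\end{proof}

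\begin{lemma}\label{lemma:parameters}
Let $A \subset T$ be a closed local $\O$-subalgebra with $\dim M/\m_AM \le \nu$. There are $y_1, \dots, y_\beta \in \m_A$ such that $\dim M/(\varpi, y_1, \dots, y_\beta)M \le \nu$.
\end{lemma}

\begin{proof}
Suppose that $j < \beta$ and that $M_j = M/(\varpi, y_1, \dots, y_j)M$ has dimension at most $d-j$. We work in the category of finitely generated $k\lb K\rb$-modules of dimension at most $d-j$, modulo those of smaller dimension. Since multiplicities are additive, all its objects have finite length.

As $\Lambda$ is noetherian, $\m_AM = (t_1, \dots, t_s)M$ for some $t_i \in \m_A$. As $d-j > \nu$, we have $(t)M_j = M_j$ in our category. By Fitting's lemma, $M_j$ is a direct sum of $A$-stable objects on which each $t_i$ is nilpotent or invertible. The summand on which they are all nilpotent is zero.

Take a maximal $A$-stable filtration of each summand. On a graded piece, every element of $A$ acts by zero or invertibly. So the annihilator of the piece is a prime ideal, and it misses some $t_i$. By prime avoidance, some $y_{j+1} \in \m_A$ acts invertibly on all the pieces. Then $\dim M_j/y_{j+1}M_j \le d-j-1$, and we conclude by induction.
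\end{proof}

Any $y_1, \dots, y_\beta \in \m_T$ make $M$ into a module over $\cL = \Lambda\lb y_1, \dots, y_\beta\rb$. The following is a special case of the existence of pure filtrations \cite{Bjo89}.

\begin{lemma}\label{lemma:pure}
For any choice of weights on $\cL$, there is a good filtration on $M$ such that every associated prime of $\gr M$ has dimension $d+1$.
\end{lemma}

\begin{proof}
Consider the right $\cL$-module $M^* = \Hom_\Lambda(M,\Lambda)$. Its Koszul resolution shows that $M \cong \Ext^\beta_\cL(M^*, \cL)$. Give $M^*$ a good filtration. A power of each $y_i$ maps $M^*$ into $M^*\m_\Lambda$, so this filtration is linearly equivalent to the $\m_\Lambda$-adic one. Hence $\gr M^*$ has dimension $d+1$, that is, codimension $\beta$.

Choose a filtered finite free resolution of $M^*$ which lifts a resolution of $\gr M^*$, and let $F^\bullet$ be its dual. The complex $\gr F^\bullet$ computes $\Ext^\bullet_{\gr\cL}(\gr M^*, \gr\cL)$, so it is exact in degree $\beta-1$. Therefore $F^{\beta-1} \to F^\beta$ is strict. For the induced good filtration on $M = H^\beta(F^\bullet)$, we obtain
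\[
\gr M \hookrightarrow \Ext^\beta_{\gr\cL}(\gr M^*, \gr\cL) \cong \Hom_{\gr\cL}\big(\gr M^*, \gr\cL/(f_1, \dots, f_\beta)\big),
\]
where $f_1, \dots, f_\beta$ is a regular sequence annihilating $\gr M^*$. The lemma follows because complete intersections are unmixed.
\end{proof}

\begin{thm}\label{thm:finite}
Let $A \subset T$ be a closed local $\O$-subalgebra with $\dim M/\m_AM \le \nu$. Choose $y_i \in \m_A$ as in Lemma \ref{lemma:parameters}, and let $S = \O\lb y_1, \dots, y_\beta\rb$ be the power series ring. Then $T$ is finite and torsion free over $S$, and $\dim M/\m_TM = \nu$.
\end{thm}

\begin{proof}
Put $M_0 = M/(\varpi,y)M$. Take $w_i = 1$, and choose $\tau, N$ so that Lemma \ref{lemma:stable} applies to the module $M$ over $\cL = \Lambda\lb y\rb$. The support of $\gr M$ then meets $\{\bw = y = 0\}$ in the support of $\gr M_0$, which has dimension at most $\nu$. This remains true for the filtration of Lemma \ref{lemma:pure}, which we use from now on. By Krull's theorem, $\dim M_0 \ge (d+1) - (\beta+1) = \nu$, so $\dim M_0 = \nu$.

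Choose homogeneous $h_1, \dots, h_\nu \in \gr\cL$ of positive degree such that $\gr M/(\bw,y,h)$ is finite-dimensional. Consider the polynomial rings
\[
P_0 = \gr S = k[\bw, y], \qquad P_1 = P_0[h_1, \dots, h_\nu].
\]
Then $\gr M$ is finite over $P_1$, which has dimension $d+1$. Since its associated primes all have dimension $d+1$, it is torsion free over $P_1$. The finite torsion free $P_1$-module $\End_{P_1}(\gr M)$ embeds in a free $P_1$-module, and hence in a free $P_0$-module.

Define
\[
\Fil^nT = \{ a \in T : a\Fil^jM \subset \Fil^{j+n}M \text{ for all } j \}.
\]
This filtration is separated, and $\gr T$ is a graded $P_0$-submodule of $\End_{P_1}(\gr M)$. Our filtration on $M$ agrees with $(\Fil^j\cL)M$ up to a bounded shift, and $T$ commutes with $\cL$. So there are constants $n_0$ and $c_0>0$ with the following properties: $T = \Fil^{-n_0}T$, and every $a \in T$ with $aM \subset \m_\Lambda^nM$ lies in $\Fil^{c_0n-n_0}T$. Lemma \ref{lemma:growth} now gives
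\[
\sum_{j \le n} \dim_k \gr^jT = O(n^{\beta+1}).
\]

The ring $P_0$ has $\beta+1$ variables, so this estimate bounds the number of $P_0$-linearly independent homogeneous elements of $\gr T$. Thus $\gr T$ has finite rank. A submodule of finite rank in a free module over a domain involves only finitely many basis vectors. It follows that $\gr T$ is finitely generated and torsion free over $P_0$. Since $S$ is complete, $T$ is finitely generated and torsion free over $S$.

Finally, a power of $\m_T$ lies in $(\varpi,y)T$, and $\m_T$ is finitely generated. Hence $\dim M/\m_TM = \dim M_0 = \nu$.
\end{proof}

\begin{corollary}\label{cor:nonvanishing}
In the situation of Theorem \ref{thm:finite}, $M$ is topologically free over $S$. For every closed point $x$ of $\Spec T[1/p]$, there is a nonzero continuous $T$-linear map $M \to \kappa(x)$.
\end{corollary}

\begin{proof}
The first assertion is the miracle flatness argument of \cite[Appendix A]{GN22}. The Koszul complex $C_\bullet$ of $(\varpi,y)$ on $M$ consists of finite free $\Lambda$-modules in degrees $0, \dots, \beta+1$. Its homology groups $H_j$ are subquotients of sums of copies of $M$ and are killed by $(\varpi,y)$. By the description of supports above, they have dimension at most $\nu$. Thus $\Ext^i_\Lambda(H_j,\Lambda) = 0$ for $i \le \beta$.

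Suppose that $j>0$ is maximal with $H_j \neq 0$. The cokernel $C'$ of $C_{j+1} \to C_j$ has projective dimension at most $\beta$, so $\Hom_\Lambda(H_j,C') = 0$ by dimension shifting. This is absurd, because $H_j \subset C'$. Therefore $\Tor_1^S(M,k) = 0$, and $M$ is a product of copies of $S$.

For each minimal prime $\q$ of $T$, choose a nonzero $a_\q \in T$ killed by $\q$. Choose a continuous $S$-linear map $\psi_\q : M \to S$ with $\psi_\q \circ a_\q \neq 0$. Let $Q$ be the image of the $T$-linear map
\[
M \longrightarrow \bigoplus_\q \Hom_S(T,S), \qquad m \longmapsto \big(a \mapsto \psi_\q(am)\big)_\q .
\]
Then $Q$ is finite and torsion free over $S$. The submodule $a_\q Q$ is nonzero and killed by $\q$, so $\q$ lies in its support. Hence $Q$ is a finitely generated $T$-module with full support, and $Q \otimes_T \kappa(x) \neq 0$ by Nakayama's lemma.
\end{proof}

\section{Infinitesimal characters of moderate growth}\label{sec:gk}
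Let $\cR \subset E\lb t_1, \dots, t_s\rb$ be the ring of series $\sum a_\gamma t^\gamma$ such that $|a_\gamma|$ is bounded by a polynomial in $|\gamma|$. Let $M$ be a finite free $\Lambda$-module with commuting topologically nilpotent endomorphisms $t_1, \dots, t_s$. Then $\cR$ and $Z(\g)$ act on $D(K) \otimes_\Lambda M$ by commuting $D(K)$-linear endomorphisms.

\begin{thm}\label{thm:gk}
Suppose that $p$ is admissible. Suppose that for every $z \in Z(\g)$ there is a monic $Q \in \cR[X]$ such that $Q(z)$ acts by zero on $D(K) \otimes_\Lambda M$. Then $\dim M/(\varpi,t)M \le \nu$.
\end{thm}

We prove this in \S\ref{subsec:proofgk}. The estimate needed to verify its hypothesis is proved in \S\ref{subsec:sen}.

\subsection{Nilpotent loops}\label{subsec:loops}
Let $H$ be a simple adjoint group over $\bk$ for which $p$ is very good. Write $\h$ for its Lie algebra, $\mathfrak t$ for the Lie algebra of a maximal torus, and $\cB$ for its flag variety. Fix a nondegenerate form $\langle\ ,\ \rangle$ on $\h$ invariant under all automorphisms of $H$.

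Let $\sigma$ be a pinned automorphism of order $m$ prime to $p$. Let it act on a variable $u$ by a primitive $m$-th root of unity, and put
\[
v = u^m, \qquad \fL = (\h \otimes \bk[u^{\pm1}])^\sigma .
\]
A $\sigma$-fixed rational point $o$ of the standard apartment defines a grading on $\h \otimes \bk[u^{\pm 1}]$ and on $\fL$. The space $u^j\mathfrak t$ has degree $j/m$, and for a root $a$ the space $u^j\h_a$ has degree $j/m + a(o)$. We take $o$ in the interior of an alcove of the twisted apartment, so that $\fL_0 = \mathfrak t^\sigma$. For an integer $e \ge 1$, set
\[
\fV = \bigoplus_{0<j\le e} \fL_j .
\]

\begin{lemma}\label{lemma:nilpotent}
The variety of those $\theta \in \fV$ which are nilpotent in $\h \otimes \bk(u)$ has dimension at most $e\dim\cB$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the function field of an irreducible component, and let $\theta \in \fV \otimes \kappa$ be its generic point. Invariant polynomials respect the grading, so the component of $\theta$ of degree $e$ is nilpotent. It lies in $v^e\mathfrak t^\sigma \otimes \kappa$, and so it is zero.

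We may view $\theta$ as a nilpotent element of the Lie algebra of a quasi-split form of $H$ over $\kappa(v)$. Since $p$ is very good, $\theta$ has an associated cocharacter defined over $\kappa(v)$ \cite{McN04}. It therefore lies in the nilradical of a parabolic subalgebra defined over $\kappa(v)$. As the group is quasi-split, we may take this to be a Borel subalgebra. We obtain a $\sigma$-equivariant morphism $\gamma : \mathbb P^1_\kappa \to \cB_\kappa$, where $\mathbb P^1$ has coordinate $u$. Away from $0$ and $\infty$, the form $\langle\ ,\ \rangle$ makes $\theta$ a cotangent vector along $\gamma$.

For a $\bk$-derivation $\partial$ of $\kappa$, extended by $\partial u = 0$, put
\[
\eta_\partial = \langle \theta, \partial\gamma \rangle .
\]
This is a $\sigma$-invariant element of $\kappa[u^{\pm1}]$, so it is a Laurent polynomial in $v$.

Let $I \subset H(\kappa(\!(u)\!))$ be the Iwahori subgroup attached to an alcove whose closure contains $o$. By the Iwasawa and Bruhat decompositions, $\gamma = i\gamma_0$ with $i \in I$ and $\gamma_0 \in \cB(\bk)$. Hence $\eta_\partial = \langle\theta, (\partial i)i^{-1}\rangle$. All terms of $(\partial i)i^{-1} \in \Lie I$ have degree at least $0$, while those of $\theta$ have positive degree. So only positive powers of $v$ occur in $\eta_\partial$. The same argument at $u = \infty$, with the opposite Iwahori subgroup, shows that only powers less than $e$ occur.

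Choose $u_1, \dots, u_e \in \bk^\times$ such that the elements $v_j = u_j^m$ are distinct. Since $\eta_\partial/v$ is a polynomial of degree at most $e-2$, Lagrange interpolation gives
\begin{equation}\label{eq:residue}
\sum_{j=1}^e c_j\,\eta_\partial(v_j) = 0, \qquad c_j = v_j^{-1}\prod_{i \neq j}(v_j-v_i)^{-1} \in \bk^\times .
\end{equation}
Consider the $\kappa$-point $(\gamma(u_j),\theta(u_j))_j$ of $(T^*\cB)^e$, and let $\omega_j$ be the Liouville $1$-form of the $j$-th factor. By \eqref{eq:residue}, $\sum c_j\omega_j$ pulls back to zero in $\Omega^1_{\kappa/\bk}$. So the image of $\operatorname{Der}_{\bk}(\kappa)$ in the tangent space is isotropic for the symplectic form $\sum c_j\,d\omega_j$. It thus has dimension at most $e\dim\cB$.

It remains to see that $\operatorname{Der}_{\bk}(\kappa)$ injects into the tangent space. A basis of $\bigoplus_{0<j\le1}\fL_j$ is a basis of $\fL$ over $\bk[v^{\pm1}]$. In this basis, $\fV$ consists of the vectors of polynomials of degree less than $e$. So $\partial\theta(u_j) = 0$ for all $j$ implies $\partial\theta = 0$. The coordinates of $\theta$ generate $\kappa$, so $\partial = 0$. Finally, $\operatorname{Der}_{\bk}(\kappa)$ has dimension equal to the transcendence degree of $\kappa$, because $\bk$ is perfect.
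\end{proof}

\subsection{Symbols of Casimir operators}\label{subsec:proofgk}
We first choose a basis of $\g$. Identify $\g$ with $\g^*$ by an invariant form. The Lie algebra $\g$ is the sum of its centre and of simple factors. Each simple factor $\g_1$ is the Lie algebra of an absolutely simple adjoint group $G_1$ over a finite extension $F/\Qp$. Let $e$ be the ramification index of $F$, let $k_F$ be its residue field, and let $\varpi_F$ be a uniformizer.

Over $F^{\mathrm{ur}}$, the group $G_1$ is quasi-split. It splits over a cyclic extension of degree $m \le 3$, and $p \nmid m$ because $p$ is admissible. The building over $F^{\mathrm{ur}}$ contains a Frobenius-stable alcove \cite[1.10.3]{Tit79}. Its barycentre $o$ defines a Moy--Prasad filtration of $\g_1$ \cite{MP94}, which we normalize so that $\varpi_F$ has degree $1$. For each embedding $\iota : k_F \to \bk$, unramified and tame descent give
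\[
\gr\g_1 \otimes_{k_F,\iota} \bk \cong \fL,
\]
with $\fL$ as in \S\ref{subsec:loops} and $v$ the symbol of $\varpi_F$.

Choose elements $\xi_i \in \g_1$ whose symbols form an $\mathbb F_p$-basis of $\bigoplus_{0<j\le e}\gr^j\g_1$. They form a $\Qp$-basis of $\g_1$. Write the degree of $\xi_i$ as $e\delta_i$, so that $\delta_i \in (0,1]$. For $a = (a_i)$ with $a_i \in \bk$, put $\theta_\iota(a) = \sum a_i\,\iota(\gr\xi_i) \in \fV$. Then
\begin{equation}\label{eq:coordinates}
a \longmapsto (\theta_\iota(a))_\iota \quad\text{is a linear isomorphism onto } \textstyle\prod_\iota \fV .
\end{equation}

Let $f$ be a coefficient of the characteristic polynomial of the $F$-linear adjoint action, homogeneous of degree $n \geq 1$. Write
\[
f\Big(\sum a_i\xi_i\Big) = \sum_{|\alpha|=n}c_\alpha a^\alpha, \qquad c_\alpha \in F.
\]
In a Chevalley basis, $f$ has integer coefficients and is invariant under the torus. So $v_p(c_\alpha) \ge \alpha\cdot\delta$. Moreover, if $\bar c_\alpha$ denotes the symbol of $c_\alpha$ when equality holds and $0$ otherwise, then
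\begin{equation}\label{eq:symbol}
f(\theta_\iota(a)) = \sum_\alpha \iota(\bar c_\alpha)a^\alpha \in \bk[v^{\pm1}].
\end{equation}

Do this for every simple factor, and add any basis of the centre, with $\delta_i = 1$. Let $X_1, \dots, X_d$ be the dual basis, multiplied by a large power of $p$ as in \S\ref{sec:iwasawa}.

\begin{proof}[Proof of Theorem \ref{thm:gk}]
Shrinking $K$ affects neither the hypothesis nor the conclusion, so we may use the group attached to the basis just chosen. Choose a rational number $w_0$ with $0 < w_0 - \frac{p}{p-1} < \min_i\delta_i$. For a large integer $j$, take the weights
\[
w_i = w_0 - \delta_i \in \Big(\frac{1}{p-1}, \frac{p}{p-1}\Big), \qquad N = p^j, \qquad \tau = N/j
\]
on $\cL = \Lambda\lb t\rb$. Write $M = \cL^r/J$, using a $\Lambda$-basis $e_1, \dots, e_r$ of $M$, and put $M_0 = M/(\varpi,t)M$. Lemma \ref{lemma:stable} applies when $j$ is large. The completion $\widehat\cL$ of $\cL[1/p]$ for $\wt$ contains $D(K)$ and $\cR$, and its graded ring is $k[\bw^{\pm1},b,t]$.

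We need two estimates, in which the implied constants do not depend on $j$. First, for fixed $a \in \cR$,
\begin{equation}\label{eq:moderate}
\wt(a) \ge N\min_{n\ge0}\big(n/j - C\log(n+2)\big) \ge -O(N\log j).
\end{equation}
Second, the term $b_i^{p^l}/p^l$ of $X_i = \log(1+b_i)$ has weight $N(p^{l-j}w_i - l)$. By the choice of $w_i$, this has a strict minimum at $l=j$. A term whose exponent is not a power of $p$ has larger weight than the term whose exponent is its $p$-part. So $X_i$ has weight $N(w_i-j)$ and the same symbol as $b_i^N/p^j$.

Fix a simple factor, a polynomial $f$ of degree $n$ as above, and $\iota$. Choose an embedding $F \to E$ inducing $\iota$. There is $z \in Z(\g)$ of the form
\[
z = \sum_{|\alpha|=n}c_\alpha X^\alpha + \sum_{|\alpha|<n}c'_\alpha X^\alpha .
\]
Each term of the first sum has weight at least $nN(w_0-j)$. The component of this weight is a unit times
\[
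\Phi = \sum_\alpha \iota(\bar c_\alpha)\,b^{N\alpha} \in k[\bw^{\pm1},b].
\]
Here $v$ is identified with a nonconstant monomial in $\bw$. The second sum has weight at least $-(n-1)jN - O(N)$, which is larger when $j$ is large.

We claim that a power of $\Phi$ annihilates $(\gr M_0)[\bw^{\pm1}]$. We may assume $\Phi \neq 0$. Then $z$ has weight $-njN + O(N)$, and its symbol is a unit times $\Phi$. Let $Q$ be as in the hypothesis, of degree $q$. By \eqref{eq:moderate}, for large $j$ the element $Q(z) \in \widehat\cL$ has the same symbol as $z^q$.

Let $\widehat J$ be the closure of $J[1/p]$ in $\widehat\cL^r$. Modulo $\widehat J$, multiplication of $e_i$ by a series in $\cR$ agrees with the action of this series on $e_i \in D(K) \otimes_\Lambda M$, since this holds for its partial sums. Hence $Q(z)e_i \in \widehat J$ for every $i$. So $\Phi^q$ annihilates $(\gr M)[\bw^{-1}] = M'[\bw^{\pm1}]$, with $M'$ as in Lemma \ref{lemma:stable}. It therefore annihilates the quotient $(\gr M_0)[\bw^{\pm1}]$, which proves the claim.

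Take $j$ large enough for all of the finitely many choices of factor, $f$ and $\iota$. Let $a \in \bk^d$ lie in the support of $\gr M_0$, and write $a^N = (a_i^N)_i$. By the claim and \eqref{eq:symbol}, $f(\theta_\iota(a^N)) = 0$ for all $f$. So every $\theta_\iota(a^N)$ is nilpotent. The same argument with $z = X_i$ shows that $a_i = 0$ whenever $X_i$ is central. The map $a \mapsto a^N$ is finite, so \eqref{eq:coordinates} and Lemma \ref{lemma:nilpotent} give
\[
\dim M_0 \le \sum_{\g_1} [k_F:\mathbb F_p]\,e\dim\cB = \nu. \qedhere
\]
\end{proof}

\subsection{The growth of Sen weights}\label{subsec:sen}
Let $\bar D$ be a continuous $n$-dimensional determinant of $G_{\Qp}$ over $k$. Its universal deformation ring $R$ is noetherian \cite{Che14}. Each point $x : R \to \bZp$ gives a semisimple representation $\rho_x$. The coefficients of the Sen polynomial of $\rho_x$ are the values at $x$ of rigid analytic functions on the generic fibre of $\Spf R$; see \cite{PQ25} or \cite[\S 2.2]{JP26}.

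\begin{lemma}\label{lemma:sen}
There is a constant $C$ with the following property. If $\varepsilon \in (0,1]$ is rational and $v_p(x(\m_R)) \ge \varepsilon$, then the Sen weights of $\rho_x$ have absolute value at most $C\varepsilon^{-C}$.
\end{lemma}

\begin{proof}
Let $L_0/\Qp$ be a finite Galois extension trivializing the semisimple representation attached to $\bar D$. The universal Cayley--Hamilton algebra $\mathcal E$ is finite over $R$ \cite[Proposition 3.6]{WE18}. For $g \in G_{L_0}$, the element $g-1$ lies in the radical of $\mathcal E/\m_R\mathcal E$ \cite[Lemma 2.10]{Che14}. So there is an integer $l$ such that any product of $l$ such elements lies in $\m_R\mathcal E$.

Enlarge the coefficient field of $\rho_x$ so that it contains an element $a$ of valuation $\varepsilon/l$. Let $W$ be a stable lattice, and let $I$ be the span, over the ring of integers, of the elements $\rho_x(g)-1$ with $g \in G_{L_0}$. The lattice $W' = \sum_{i<l}a^{-i}I^iW$ satisfies $IW' \subset aW'$. In a basis of $W'$, we therefore have $\rho_x \equiv 1 \bmod a$ on $G_{L_0}$.

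Let $L_{i+1}$ be the maximal abelian extension of $L_i$ of exponent $p$. It is finite and Galois over $\Qp$. If $v_p(\rho_x-1) \ge \eta$ on $G_{L_i}$, then $v_p(\rho_x-1) \ge \min(2\eta,\eta+1)$ on $G_{L_{i+1}}$. Let $c_1$ be a constant depending only on $p$, to be chosen below. For some $i = O(1+\log(1/\varepsilon))$, we have $\rho_x \equiv 1 \bmod p^{c_1}$ on $G_{L_i}$.

We next bound the ramification of $L_i$. Write $G^u$ for the upper ramification groups of $G_{\Qp}$. Suppose that $G^u \subset G_{L_i}$ for all $u > u_i \ge 0$. For such $u$, we have $G^u = G_{L_i}^{\psi(u)}$, where the Herbrand function satisfies $\psi(u) \ge e(L_i/\Qp)(u-u_i)$. Units of level greater than $2e(L_i/\Qp)$ are $p$-th powers. By class field theory, we may take $u_{i+1} = u_i+2$. So $G^u \subset G_{L_i}$ for a positive integer $u = O(1+\log(1/\varepsilon))$.

Put $j = 2u+2$, $F_j = \Qp(\mu_{p^j})$ and $L = L_iF_j$. For a finite Galois extension $L'/\Qp$, the different has valuation
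\[
\int_{-1}^\infty \big(1 - |\Gal(L'/\Qp)^t|^{-1}\big)\,dt .
\]
The integrands for $L$ and $F_j$ agree when $t \ge u$. When $t \le u$, the group $\Gal(F_j/\Qp)^t$ has order at least $p^{j-u}$. So the different of $L/F_j$ has valuation at most $(u+1)p^{u-j} \le 1$. The group $G^j$ fixes $L$ and surjects onto $\Gal(F_\infty/F_j)$, so $LF_\infty = L \otimes_{F_j}F_\infty$. Using a dual basis for the trace form, we get
\[
p\,\O_{LF_\infty} \subset \O_L \otimes_{\O_{F_j}}\O_{F_\infty} \subset \O_{LF_\infty}.
\]

Let $\gamma$ generate $\Gal(LF_\infty/L)$. Tate's normalized trace $\widehat F_\infty \to F_j$, and the inverse of $\gamma-1$ on its kernel, have norms bounded in terms of $p$ alone \cite[\S 3.1]{Tat67}. By the inclusions above, the same is true for $\widehat{LF_\infty} \to L$.

Now apply Sen's method in the quantitative form of \cite[\S 3.2]{BC08} to $\rho_x|_{G_L}$, regarded as a $\Qp$-linear representation. If $c_1$ is large enough in terms of these two bounds, it gives a basis of $\rho_x \otimes_{\Qp} \mathbb C_p$ fixed by $G_{LF_\infty}$, on which $\gamma$ acts by a matrix $U \equiv 1 \bmod p^2$ with entries in $L$. The Sen operator is $\log U/\log\chi_{\mathrm{cyc}}(\gamma)$. Its eigenvalues have absolute value at most $p^j$, and $j = O(1+\log(1/\varepsilon))$.
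\end{proof}

\begin{prop}\label{prop:sen}
There are $t_1, \dots, t_s \in \m_R$ with the following property. For each coefficient $a$ of the Sen polynomial, there is a monic $Q \in \cR[X]$ such that $Q(a)$ vanishes at every point $x : R \to \bZp$.
\end{prop}

\begin{proof}
Every $x$ factors through $R/\q$ for some minimal prime $\q$ not containing $p$. We may treat these primes separately, and then join the lists of variables and multiply the polynomials. Choose $t_i \in \m_R$ so that $R/\q$ is a finite extension of $\O\lb t\rb$.

Let $D_\varepsilon$ be the closed polydisc $v_p(t_i) \ge \varepsilon$, with $\varepsilon \le 1$. Its preimage $Y_\varepsilon$ in the generic fibre of $\Spf R/\q$ is an affinoid, and $\O(Y_\varepsilon)$ is finite and torsion free over $\O(D_\varepsilon)$. A fixed power of $\m_R$ lies in $(p,t)+\q$. So Lemma \ref{lemma:sen} gives $\sup_{Y_\varepsilon}|a| \le C\varepsilon^{-C}$, for a new constant $C$.

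Let $Q = X^q + \sum_{i \geq 1} a_iX^{q-i}$ be the characteristic polynomial of multiplication by $a$, taken over the fraction field of $\O(D_\varepsilon)$. It does not depend on $\varepsilon$, and $Q(a) = 0$. Since $\O(D_\varepsilon)$ is normal, $a_i \in \O(D_\varepsilon)$. Moreover $\sup_{D_\varepsilon}|a_i| \le \sup_{Y_\varepsilon}|a|^i$ by \cite[\S 6.2.2]{BGR84}. Taking $\varepsilon = 1/(1+|\gamma|)$ bounds the coefficient of $t^\gamma$ in $a_i$ by a polynomial in $|\gamma|$.
\end{proof}

\section{Main results}\label{sec:main}
We return to the completed homology $M$ and the Hecke algebra $\T$ of \S\ref{sec:conj}.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Apply Theorem \ref{thm:finite} and Corollary \ref{cor:nonvanishing} to $M_\m$, with $A = T = \T_\m$. A nonzero continuous $\T$-linear map $M \to \kappa(x)$ is the same thing as an eigenvector for $x$ in completed cohomology with coefficients in $\kappa(x)$.
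\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal X$ be the set of classical points occurring in \ref{R2}. Suppose that an endomorphism $a$ of $D(K) \otimes_\Lambda M$ acts by zero on $\cA_\lambda$ whenever $\chi_\lambda(z_0) \neq 0$. Then $z_0a$ acts by zero on every $\cA_\lambda$, so $z_0a = 0$ by \eqref{eq:density}. Since $D(K)$ is a domain, $a = 0$.

In particular, $\T$ embeds in $\prod_{x \in \mathcal X}\bZp$. Being compact, it is the inverse limit of its images in the finite subproducts. On each finite subproduct, the representations $\rho_x$ define a continuous determinant of $G_\Q$. By \ref{R2}, the Chebotarev density theorem and \cite[Corollary 1.14]{Che14}, this determinant takes values in the image of $\T$. In the limit we get a continuous determinant of $G_\Q$ over $\T$.

Enlarge $E$ so that $\T/\m = k$. Restricting the determinant to $G_{\Qp}$ gives a local homomorphism $R \to \T_\m$, with $R$ as in \S\ref{subsec:sen}. Let the elements $t_i$ of Proposition \ref{prop:sen} act on $M_\m$ through this homomorphism.

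Let $z$ be a coefficient of $P$, and let $Q$ be the polynomial attached by Proposition \ref{prop:sen} to the corresponding coefficient of the Sen polynomial. Suppose that $\chi_\lambda(z_0) \neq 0$. The operator $Q(z)$ acts semisimply on $(\cA_\lambda)_\m$, and all its eigenvalues vanish by \ref{R2}. By the first paragraph, $Q(z) = 0$ on $D(K) \otimes_\Lambda M_\m$.

Thus the coefficients of $P$ are integral over $\cR$, in the commutative ring of operators generated by $\cR$ and $Z(\g)$. By \ref{R1}, so is all of $Z(\g)$. Theorem \ref{thm:gk} now gives
\[
\dim M/\m M \le \dim M_\m/\m_RM_\m \le \dim M_\m/(\varpi,t)M_\m \le \nu,
\]
and Theorem \ref{thm:criterion} applies.
\end{proof}

\begin{corollary}
Under the hypotheses of Theorem \ref{thm:main}, $\T_\m$ is a finite module over the local pseudodeformation ring $R$.
\end{corollary}

\begin{proof}
By the last display, we may take $A$ in Theorem \ref{thm:finite} to be the image of $R$.
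\end{proof}

By a \emph{definite classical group} we mean a group $\Res_{F/\Q}G_0$ with compact real points, where $F$ is totally real and $G_0$ is an inner form of a quasi-split symplectic, special orthogonal or unitary group. Put $F'=F$, except in the unitary case, where $F'$ is the CM field defining $G_0$. We use the following theorem of Shin \cite{Shi24}, which is conditional on the twisted weighted fundamental lemma.

\begin{quote}
Let $\pi$ be an automorphic representation of a definite classical group whose infinitesimal character is regular in the standard representation of the dual group. Then there is a continuous $p$-adic representation of $G_{F'}$ attached to $\pi$ and the standard representation. Up to a fixed normalizing twist, its Frobenius classes at almost all places are given by the Satake parameters of $\pi$, and its Hodge--Tate weights are given by the infinitesimal character of $\pi$.
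\end{quote}

\begin{corollary}\label{cor:classical}
Assume the twisted weighted fundamental lemma. Let $G$ be a quotient of a product of definite classical groups by a central subgroup, and let $p$ be admissible for $G$. Then the conclusions of Theorem \ref{thm:criterion} hold for every tame level and every $\m$. In particular, Conjecture \ref{conj:emerton} holds at every odd prime for the definite inner forms of $\mathrm{SO}_n$, $\mathrm{Sp}_{2n}$, $\mathrm{PGSO}_{2n}$ and $\mathrm{PGSp}_{2n}$ over totally real fields.
\end{corollary}

\begin{proof}
Let $G' \to G$ be the quotient map, and let $x$ be a classical point of weight $\lambda$. A suitable translate of an eigenform for $x$ pulls back to a nonzero automorphic form on $G'$. So there is an automorphic representation $\pi'$ of $G'$ of weight $\lambda$ whose Satake parameters, at almost all primes, are the images of those of $x$ under ${}^LG \to {}^LG'$.

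The regularity condition in Shin's theorem holds for every factor of $\pi'$ unless $\chi_\lambda(z_0) = 0$, where $z_0 \neq 0$ is the product of the corresponding discriminants. When it holds, let $\rho_x$ be the direct sum of the inductions to $G_\Q$ of the Galois representations attached to the factors of $\pi'$.

Let $r$ be the sum of the corresponding inductions of the standard representations, pulled back to the dual group of $G$. The Satake isomorphism at $\ell$ is integral away from $\ell$. So the normalized characteristic polynomials of the Satake parameters in $r$ define polynomials $H_\ell \in \T[X]$. The Harish-Chandra isomorphism likewise defines $P$, and \ref{R2} holds. The dual group of $G$ maps to that of $G'$ with finite kernel, and the standard representations are faithful. Hence $r$ has finite kernel, and \ref{R1} holds as in Remark \ref{rmk:BG}. Now apply Theorem \ref{thm:main}.
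\end{proof}

\begin{rmk}
Admissibility of $p$ enters only through Theorem \ref{thm:gk}. It is used there for tame descent, for the invariant form, and for the rationality of the Borel subalgebra in Lemma \ref{lemma:nilpotent}. Theorem \ref{thm:criterion} has no such restriction.
\end{rmk}

\end{document}
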